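\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\sC}{\mathcal{C}}
\newcommand{\sF}{\mathcal{F}}
\newcommand{\sG}{\mathcal{G}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sY}{\mathcal{Y}}
\newcommand{\Sw}{\operatorname{Sw}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\Fr}{\operatorname{Fr}}
\newcommand{\ov}{\overline}
\newcommand{\sumst}{\sideset{}{^*}\sum}

\begin{document}
\title{Non-abelian class field theory without a modulus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a compatible family of $\ell$-adic local systems on the curves of a smooth variety over a finite field comes from a local system on the variety, as soon as its Swan conductors on the general complete intersection curves of one large degree are small compared with the genus. No modulus is assumed. This gives a gap theorem: in dimension $d$, the conductors on complete intersections of degree $\delta$ hypersurfaces grow either at most like $\delta^{d-1}$ or at least like $\delta^d$. Deligne's existence conjecture is a special case. On the regular locus of a normal projective variety, no condition on ramification is needed.
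\end{abstract}

\maketitle

\section{Introduction}

Class field theory recovers the abelian \'etale covers of a variety over a finite field from its closed points and the relations which hold among them on curves. For smooth projective varieties, this is the theorem of Kato and Saito \cite{KS} (see \cite{Lu} for a recent account). Krishna extended it to a class of singular schemes, using the Levine--Weibel group $A_0(X)$ of 0-cycles of degree zero.

\begin{thm}[\cite{Kr}]\label{thm:Krishna}
Let $X$ be a geometrically integral projective scheme of dimension at least two over a finite field, with isolated singularities. Then reciprocity identifies $A_0(X)$ with the geometric part of $\pi_1^{\rm ab}(X_{\rm reg})$, and both groups are finite.
\end{thm}

Further normal varieties were treated in \cite{GK}. For a general smooth variety, one has to bound the wild ramification by a modulus. The resulting theory is due to Kerz and Saito \cite{KeS} (see \cite{BKS} for characteristic two).

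The non-abelian form of the problem goes back to Wiesend, Drinfeld and Deligne. Let $k$ be a finite field and let $\ell$ be a prime invertible in $k$. Let $\sO$ be the ring of integers in a finite extension of $\mathbb{Q}_\ell$, with residue field $\F$. A \emph{skeleton sheaf} of rank $n$ on a smooth $k$-variety $U$ is a map $f$ from the closed points of $U$ to polynomials over $\sO$ with the following property. For each smooth curve $C$ with a morphism to $U$, the pull-back of $f$ is the system of Frobenius characteristic polynomials of a continuous representation $\rho_C:\pi_1(C)\to\GL_n(\sO)$. In the pull-back, the eigenvalues are raised to the degree of the residue field extension. The same rule defines $f(x)$ for a point $x$ with values in any finite field.

We call $f$ \emph{lisse} if it comes from a representation $\pi_1(U)\to\GL_n(\sO)$. We write $\Sw(f|C)$ for the sum of the Swan conductors of $\rho_C$ at the geometric points at infinity of $C$. Building on \cite{Wi} and \cite{KSc}, Drinfeld proved the following.

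\begin{thm}[{\cite[Theorem~2.5]{Dr}}]\label{thm:Drinfeld}
A skeleton sheaf on $U$ is lisse if there is a dominant \'etale morphism $Y\to U$ such that $\rho_C$ is tame for every smooth curve $C\to Y$.
\end{thm}

Some hypothesis on ramification is necessary in general (see \cite{Dr}). The difficulty is to construct $Y$ from a numerical one.

\subsection{Main results}
Let $X\subset\PP^M_k$ be a geometrically integral projective scheme of dimension $d\ge2$, with arbitrary singularities, and let $U\subset X$ be a smooth dense open subscheme. Let $H_\delta$ be the degree $\delta$ part of the homogeneous coordinate ring of $X$. Its dimension $h(\delta)$ is asymptotic to $(\deg X)\delta^d/d!$. We view $T_\delta=H_\delta^{d-1}$ as an affine space, and let $C_t\subset U$ be the zero scheme of $t\in T_\delta$. For general $t$, this is a smooth curve whose degree is of order $\delta^{d-1}$ and whose genus is of order $\delta^d$.

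\begin{thm}\label{thm:main}
Let $f$ be a skeleton sheaf of rank $n$ on $U$. Let $\delta\ge2$ and $s\ge1$ be integers such that
\begin{equation}\label{eqn:threshold}
12\,|\GL_n(\F)|\cdot s\le h(\lfloor\delta/2\rfloor).
\end{equation}
Assume that $\Sw(f|C_t)\le s$ for all closed points $t$ of some dense open subset of $T_\delta$. Then $f$ is lisse.
\end{thm}

A modulus bounds the conductor on every curve by a multiple of its degree. Theorem~\ref{thm:main} allows a small multiple of the genus, and it asks nothing of the conductors on the remaining curves. The existence of a modulus thus becomes a conclusion, and intermediate rates of growth are excluded.

\begin{cor}\label{cor:gap}
Every skeleton sheaf $f$ on $U$ satisfies one of the following, for some constant $c>0$.
\begin{enumerate}
\item It is lisse, and for every $\delta$ we have $\Sw(f|C_t)\le c\,\delta^{d-1}$ for general $t\in T_\delta$.
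\item It is not lisse, and for every large $\delta$ the closed points $t$ with $\Sw(f|C_t)\ge c\,\delta^{d}$ are Zariski dense in $T_\delta$.
\end{enumerate}
\end{cor}

We do not know whether the exponent in (2) is optimal. In particular, we do not know whether any finite bound $s$ would suffice in Theorem~\ref{thm:main}.

\subsection{Deligne's conjecture}
Let $D$ be an effective Cartier divisor supported on the boundary of a normal compactification of a smooth variety. The ramification of $f$ is \emph{bounded by $D$} if the Swan divisor of each $\rho_C$ is at most the pull-back of $D$ to the smooth completion of $C$. Deligne asked whether every such $f$ is lisse (see \cite[\S2]{EK}). The rank one case is the theorem of Kerz and Saito mentioned above.

\begin{cor}\label{cor:Deligne}
A skeleton sheaf with bounded ramification on a smooth variety over $k$ is lisse.
\end{cor}

\subsection{Singular schemes}
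In the situation of Theorem~\ref{thm:Krishna}, the general curve avoids the singularities. This gives a counterpart of that theorem in any rank.

\begin{cor}\label{cor:sing}
If $X$ is regular in codimension one, then every skeleton sheaf on $X_{\rm reg}$ is lisse.
\end{cor}

Here $\rho_C$ is required to exist also for the curves which run into the singular locus, but its ramification there is unrestricted.

\subsection{Outline}
Tame covers of a curve are rigid, and this is what makes Wiesend's method work. Wild covers move in families. The skeleton sheaf selects one cover of each $C_t$, and there is no evident reason for this selection to be algebraic in $t$.

We use the fact that the number $r$ of wild parameters is smaller than the number of general points through which $C_t$ can pass. High tensor powers of the trace functions on $C_t$ are almost orthogonal. Averaging the corresponding projectors over $t$ gives an algebraic kernel on a power of $U$ with small Hilbert--Schmidt norm. This leads to an inverse theorem (Theorem~\ref{thm:inverse}): a function which correlates with the selected covers must correlate with a sheaf on $U$. Section~\ref{sec:prelim} contains the preparations, and Section~\ref{sec:inverse} proves the inverse theorem. In Section~\ref{sec:final}, we use it to construct the cover required in Theorem~\ref{thm:Drinfeld}.

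Several ideas are borrowed. Almost orthogonality of trace functions is used as in \cite{FKM}, and the passage from a mean value bound to a generic bound is as in \cite{Xu}. Section~\ref{sec:final} uses the energy increment argument of regularity lemmas (compare the algebraic regularity lemma of \cite{Ta}). The problem itself resembles the low degree tests of \cite{AS}.

\section{Complete intersection curves and their covers}\label{sec:prelim}

We fix $\delta\ge2$ and set $\delta'=\lfloor\delta/2\rfloor$ and $T=T_\delta$. We also fix an isomorphism $\Ql\simeq\mathbb{C}$. Schemes are separated and of finite type. The letter $F$ denotes a finite extension of $k$ inside $\ov k$, and $Q=|F|$.

Implied constants may depend on the schemes, morphisms and sheaves under discussion. They do not depend on $F$, or on the choice of $F$-points in a parameter space. We use the Lang--Weil estimates, the Chebotarev theorem and Deligne's bound in this uniform form. They follow from the trace formula, constructibility of direct images with compact support, and \cite[3.3.1]{De}. Deligne's bound says that the trace function of a lisse sheaf of weights $\le0$ on a smooth curve has sum $O(Q^{1/2})$ if its $H^2_c$ vanishes.

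\subsection{Points on general curves}

\begin{lem}\label{lem:Bertini}
There is a dense open $T^\circ\subset T$ over which the $C_t$ form a smooth family $\sC\to T^\circ$ of geometrically irreducible curves, such that no non-zero element of $H_{\delta'}$ vanishes on any geometric fibre.
\end{lem}
\begin{proof}
It suffices to treat the geometric generic point $t=(t_1,\dots,t_{d-1})$. By the Bertini theorems \cite[I.6]{Jo}, $C_t$ is smooth, and $X_i=X\cap\{t_1=\dots=t_i=0\}$ is irreducible and generically reduced. Its degree is $\delta^i\deg X$. A form of degree $\delta'<\delta$ which does not vanish on $X_{i-1}$ therefore cannot vanish on $X_i$, by B\'ezout's theorem.
\end{proof}

We are free to shrink $T^\circ$. Let $\Omega_i\subset U^i$ be the open set of tuples which impose independent conditions on $H_\delta$. For $x\in\Omega_i(F)$, the elements of $T(F)$ vanishing at $x$ form a subspace $T_x$ of codimension $i(d-1)$. We write
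\[
\int_{U^i}=Q^{-id}\sum_{U(F)^i},\qquad \int_{C_t^i}=Q^{-i}\sum_{C_t(F)^i}.
\]
The corresponding Hermitian products are denoted by $\langle\ ,\ \rangle$ and $\langle\ ,\ \rangle_t$. We write $\E_t$ for the average over $T(F)$. Quantities defined only for $t\in T^\circ$ are extended by zero.

Let $y\in\Omega_{i'}(F)$, where $i'=0$ is allowed. If $\psi(t,x)$ vanishes unless $(x,y)\in\Omega_{i+i'}$, then interchanging the sums gives
\begin{equation}\label{eqn:Fubini}
\E_{t\in T_y}\int_{C_t^i}\psi(t,x)\,dx=\int_{U^i}\E_{t\in T_{x,y}}\psi(t,x)\,dx .
\end{equation}

\begin{lem}\label{lem:sample}
If $\psi=O(1)$ is a function on $U(F)$, then $\int_{C_t}\psi=\int_U\psi+O(Q^{-1/4})$ for all $t\in T(F)$ outside a proportion $O(Q^{-1/2})$.
\end{lem}
\begin{proof}
The events $x\in C_t$, for $x\in U(F)$, are pairwise independent and have probability $Q^{1-d}$. Hence $\int_{C_t}\psi$ has mean $\int_U\psi$ and variance $O(Q^{-1})$.
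\end{proof}

We call a non-empty tuple of points \emph{tied} if every form of degree $\delta$ which vanishes at all entries but one also vanishes at the remaining entry.

\begin{lem}\label{lem:tied}
Let $t\in T^\circ$ and $1\le i\le h(\delta')$. Then $\Omega_i\cap C_t^i$ is dense in $C_t^i$, and the tied tuples form a constructible subset of $C_t^i$ of dimension at most $i/2$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:Bertini}, up to $h(\delta')$ algebraically independent points of $C_t$ impose independent conditions on $H_{\delta'}$, and hence on $H_\delta$. This gives the first assertion.

Suppose that a tuple has transcendence degree $b>i/2$. Choose $b$ algebraically independent entries. The evaluations at the other $i-b$ entries span a subspace of dimension less than $b$ in the dual of $H_{\delta'}$. So there are a chosen entry $y$ and a form of degree $\delta'$ which vanishes at those $i-b$ entries but not at $y$. Another form of degree $\delta'$ vanishes at all the chosen entries except $y$. We multiply the two forms, and also a linear form not vanishing at $y$ if $\delta$ is odd. The product shows that the tuple is not tied.
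\end{proof}

\subsection{Trace functions}
By a \emph{trace function} on a $k$-scheme $Y$, we mean an integral linear combination of Frobenius trace functions of mixed constructible $\Ql$-sheaves. It is defined on $Y(F)$ for all $F$. This class is stable under products, pull-backs, summation along fibres, and multiplication by $Q^{\pm1}$.

\begin{lem}\label{lem:weights}
Let $Y$ be integral, and let $\theta$ be a trace function on $Y$ such that $\sum_{Y(F)}|\theta|=O(Q^{\dim Y})$ for all $F$. Then, on a dense open subset, $\theta$ is a linear combination of trace functions of lisse sheaves which are pure of weights $\le0$. In particular, it is bounded there.
\end{lem}
\begin{proof}
After shrinking $Y$ and replacing $k$ by its field of constants, we can assume that $Y$ is smooth and geometrically connected, and that $\theta=\sum n_i\theta_i$ with $n_i\neq0$. Here the $\theta_i$ come from pairwise non-isomorphic irreducible lisse sheaves $\sG_i$. These are pure by \cite[3.4.1]{De}. Let $w$ be the largest weight, and let $\theta'$ be $Q^{-w/2}$ times the sum of the terms of weight $w$. Then $\theta'=O(1)$ and $\theta=Q^{w/2}(\theta'+O(Q^{-1/2}))$.

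If $[F:k]=\nu$, the mean of $|\theta'|^2$ on $Y(F)$ is
\[
\sum_{i,j}n_in_j\operatorname{Tr}(\Fr^\nu\mid M_{ij})+O(Q^{-1/2}).
\]
Here $i,j$ run over the terms of weight $w$, and $M_{ij}$ is the space of geometric coinvariants of $\sG_i\otimes\sG_j^\vee$. This sheaf is semisimple and pure of weight zero. So the eigenvalues on $M_{ij}$ have absolute value one. The eigenvalue $1$ occurs once if $i=j$, and does not occur otherwise. The Ces\`aro mean of the displayed expression in $\nu$ therefore tends to $\sum n_i^2\ge1$. As $\theta'$ is bounded, the mean of $|\theta'|$ does not tend to zero. The hypothesis now forces $w\le0$.
\end{proof}

\subsection{Counting wild covers}
Let $A$ be a finite group and let $Y\to C_t$ be an $A$-torsor. We define its \emph{wildness} by
\[
w(Y)=|A|\,\chi_c(C_t)-\chi_c(Y)=\sum_y(d_y-e_y+1).
\]
The sum is over the geometric points at infinity of $Y$, with $d_y$ the exponent of the different and $e_y$ the ramification index. The equality is the Riemann--Hurwitz formula.

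\begin{lem}\label{lem:covers}
Fix $A$ and an integer $r\ge0$.
\begin{enumerate}
\item There are a scheme $Z_A\to T^\circ$ and an $A$-torsor on $\sC\times_{T^\circ}Z_A$ with the following property. For every $t\in T^\circ(F)$, its fibres at the $F$-points of $Z_A$ above $t$ are, up to isomorphism, exactly the $A$-torsors on $C_t$ of wildness at most $r$.
\item For $t\in T^\circ(F)$, these torsors fall into $O(Q^r)$ isomorphism classes.
\end{enumerate}
\end{lem}
\begin{proof}
The genus of $C_t$ and its number of points at infinity are bounded. Hence the geometric components of the smooth completion $\ov Y$ of such a torsor have bounded genus. A fixed power of the pull-back of the hyperplane bundle under $\ov Y\to X$ is then very ample. It is $A$-equivariant and has bounded degree. So $\ov Y$ embeds over $F$ in $\PP^a\times X$, with $A$ acting linearly on $\PP^a$, and there are finitely many possibilities for $a$ and for the Hilbert polynomial.

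The triples formed by $t$, a subscheme with one of these Hilbert polynomials, and a homomorphism $A\to\GL_{a+1}$ are parametrized by a scheme of finite type. The condition that the part of the subscheme above $U$ be an $A$-torsor over $C_t$ of wildness at most $r$ is constructible. We obtain (1) by stratifying this locus.

For (2), we can pass to subgroups of $A$ and count connected torsors. Let $v$ be a place at infinity of $C_t$. Let $e_v$, $f_v$ and $d_v$ be the ramification index, residue degree and different exponent above $v$, and set $c_v=d_v-e_v+1$. Then $\sum_v\deg(v)f_vc_v\le r$, and these numerical data range over a finite set of bounded size.

Serre's mass formula \cite{Se} says that, for a local field with $Q'$ elements in its residue field, $\sum_L (Q')^{-c(L)}=e$. Here $L$ runs over the totally ramified extensions of degree $e$ in a separable closure, and $c(L)=d(L)-e+1$. So there are at most $e_vQ^{\deg(v)f_vc_v}$ possible local extensions at $v$, and $O(Q^r)$ possible collections of local extensions.

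Fix one Galois cover $Y$ with a given collection. If $Y'$ is another, their compositum is an everywhere unramified cover of $\ov Y$ of degree at most $|A|$. The group $\pi_1(\ov Y)$ has a bounded number of topological generators by \cite[X.2.6]{SGA1}. So there are $O(1)$ possible composita. Each is Galois over $C_t$ of bounded degree, and accounts for $O(1)$ torsors $Y'$.
\end{proof}

\section{An inverse theorem}\label{sec:inverse}

A \emph{family on $U$} consists of a $k$-scheme $S$, an open subscheme $V\subset S\times U$, and a lisse sheaf $\sG$ on $V$ which is pure of weight $\le0$. For $\sigma\in S(F)$, we let $\theta_\sigma$ be the trace function of $\sG$ on $V_\sigma(F)$, extended by zero to $U(F)$.

A \emph{family on curves} consists of a scheme $Z\to T^\circ$ and a lisse sheaf $\sF$ with finite monodromy on $\sC\times_{T^\circ}Z$, such that every fibre $\sF_z$ is geometrically irreducible. For $z\in Z_t(F)$, we let $\chi_z$ be the trace function of $\sF_z$ on $C_t(F)$. We say that the family has \emph{at most $r$ moduli} if, for all $F$ and $t\in T^\circ(F)$, the sheaves $\sF_z$ with $z\in Z_t(F)$ fall into $O(Q^r)$ geometric isomorphism classes. This property passes to subschemes of $Z$.

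Now let $F$ run through a sequence of fields with $Q\to\infty$. Suppose that for each of them we are given a function $u=O(1)$ on $U(F)$. We call $u$ \emph{uniform} if
\[
\max_{\sigma\in S(F)}|\langle u,\theta_\sigma\rangle|\to0
\]
for every family on $U$. A maximum over the empty set is zero.

\begin{thm}\label{thm:inverse}
Let $r\ge1$ be an integer with $12r\le h(\delta')$, and let $(Z,\sF)$ be a family on curves with at most $r$ moduli. If $u$ is uniform, then
\[
\E_t\max_{z\in Z_t(F)}|\langle u,\chi_z\rangle_t|\to0 .
\]
\end{thm}

The proof occupies this section. We set $m=6r$ and $a(z)=\langle u,\chi_z\rangle_t$. For a tuple $x=(x_1,\dots,x_i)$, we write $u^{\otimes i}(x)=u(x_1)\cdots u(x_i)$, and similarly for $\chi_z$.

\subsection{Reductions}
We argue by induction on $\dim Z$. We can thus assume that $Z$ is integral, and we can replace it by any dense open subscheme. The theorem is clear unless $Z$ dominates $T$. So we assume that the non-empty fibres of $Z\to T$ have dimension $b=\dim Z-\dim T$.

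For a geometric point $z$ above $t$, let $R_z\subset Z_t$ be the set of $z'$ such that $\sF_{z'}$ is geometrically isomorphic to $\sF_z$. This equivalence relation is constructible, since it is given by $H^2_c(\sF_z\otimes\sF_{z'}^\vee)\ne0$. Let $e=\max_z\dim R_z$. We shrink $Z$ so that $e$ is as small as possible. The assumption on moduli gives $|Z(F)|=O(Q^{\dim T+r+e})$ for all $F$. Hence
\begin{equation}\label{eqn:moduli}
b-e\le r .
\end{equation}
We write $\sum^*_z$ for $Q^{-e}\sum_{z\in Z_t(F)}$, so that $\sum^*_z1=O(Q^{b-e})$.

\begin{lem}\label{lem:reduce}
It suffices to show that $\E_t\sum^*_z|a(z)|^{2m}\to0$.
\end{lem}
\begin{proof}
Let $B\subset Z$ be the set of $z$ which do not lie on exactly one $e$-dimensional geometric irreducible component of the closure of $R_z$. It is constructible, and it meets each class in dimension less than $e$. By the minimality of $e$, it is not dense. So the induction hypothesis applies to its closure.

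If $z\in Z(F)$ lies outside $B$, then the component in question is defined over $F$. By Lang--Weil, $R_z$ has at least $Q^e/2$ rational points when $Q$ is large. For each such point $z'$, the function $\chi_{z'}$ is $\chi_z$ times a root of unity, by Schur's lemma. Hence $|a(z)|^{2m}\le2\sum^*_{z'}|a(z')|^{2m}$.
\end{proof}

\subsection{Almost orthogonality}
Deligne's bound gives $\langle\chi_z,\chi_{z'}\rangle_t=O(Q^{-1/2})$ unless $z'\in R_z$. By \eqref{eqn:moduli}, we have for $i\ge2r$ and all $z\in Z_t(F)$
\begin{equation}\label{eqn:rows}
\sumst_{z'}|\langle\chi_z,\chi_{z'}\rangle_t|^i=O(1+Q^{b-e-i/2})=O(1).
\end{equation}
The norm of a Hermitian matrix is at most its largest absolute row sum. We apply this to the Gram matrix of the vectors $Q^{-e/2}\chi_z^{\otimes i}$. For any function $\psi$ on $C_t(F)^i$, we get
\begin{equation}\label{eqn:Bessel}
\sumst_z|\langle\psi,\chi_z^{\otimes i}\rangle_t|^2=O\Big(\int_{C_t^i}|\psi|^2\Big)\qquad(i\ge2r).
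\end{equation}
Taking $\psi=u^{\otimes2r}$ and using $a(z)=O(1)$, we obtain
\begin{equation}\label{eqn:moments}
\sumst_z|a(z)|^i=O(1)\qquad(i\ge4r).
\end{equation}

\subsection{An algebraic kernel}
For $x,y\in C_t(F)^m$, set
\[
\Pi_t(x,y)=\sumst_z\chi_z^{\otimes m}(x)\,\ov{\chi_z^{\otimes m}(y)} .
\]
We define $K(x,y)=\E_{t\in T_{x,y}}\Pi_t(x,y)$ if $(x,y)\in\Omega_{2m}(F)$, and $K(x,y)=0$ on the rest of $U(F)^{2m}$. For $z\in Z_t(F)$ and $x\in U(F)^m$, we put
\[
\Theta_z(x)=\int_{C_t^m}K(x,y)\,\chi_z^{\otimes m}(y)\,dy .
\]
These functions do not involve $u$, and they are defined for every $F$. By construction, $\Theta$ and its complex conjugate are trace functions on $Z\times U^m$.

\begin{prop}\label{prop:Theta}
There is a dense open $Z^\circ\subset Z$ such that
\[
\max_{z\in Z^\circ(F)}|\langle u^{\otimes m},\Theta_z\rangle|\to0 .
\]
\end{prop}
\begin{proof}
By the Cauchy--Schwarz inequality, \eqref{eqn:Fubini} and \eqref{eqn:rows}, we have
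\[
\int_{U^{2m}}|K|^2\le\E_t\int_{C_t^{2m}}|\Pi_t|^2
=\E_t\sumst_z\sumst_{z'}|\langle\chi_z,\chi_{z'}\rangle_t|^{2m}=O(Q^{b-e}).
\]
For fixed $x$, the function $K(x,\cdot)$ is supported on $\Omega_m$. So \eqref{eqn:Bessel} and \eqref{eqn:Fubini} give
\[
\E_t\sumst_z|\Theta_z(x)|^2=O\Big(\int_{U^m}|K(x,y)|^2\,dy\Big).
\]
We integrate in $x$ and multiply by $Q^{\dim T+e}$. This shows, for every $F$, that
\begin{equation}\label{eqn:mean}
\sum_{z\in Z(F)}\int_{U^m}|\Theta_z|^2=O(Q^{\dim T+b})=O(Q^{\dim Z}).
\end{equation}
Thus Lemma~\ref{lem:weights} applies to the trace function $z\mapsto\int|\Theta_z|^2$ on $Z$. By Cauchy--Schwarz, it also applies to $\Theta$ on the integral scheme $Z\times U^m$. We obtain dense open subschemes $Z^\circ\subset Z$ and $W\subset Z\times U^m$ with the following properties. For $z\in Z^\circ(F)$, the fibre $W_z$ is non-empty and $\int|\Theta_z|^2=O(1)$. On $W$, the function $\Theta$ is a linear combination of trace functions of lisse pure sheaves of weights $\le0$.

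Let $z\in Z^\circ(F)$. The complement of $W_z$ has measure $O(Q^{-1})$, so it contributes $O(Q^{-1/2})$ to $\langle u^{\otimes m},\Theta_z\rangle$. The sheaves on $W$ can be regarded as finitely many families on $U$, with parameter space $Z\times U^{m-1}$. We integrate in the last variable first and use the uniformity of $u$. This shows that the contribution of $W_z$ tends to zero, uniformly in $z$.
\end{proof}

\subsection{Dependent tuples}
We define two functions supported on $\Omega_m(F)$ by
\[
\tilde v(y)=\int_{U^m}K(y,x)\,u^{\otimes m}(x)\,dx,\qquad
v(y)=\E_{t\in T_y}\sumst_z a(z)^m\chi_z^{\otimes m}(y).
\]
We have $v=O(1)$ by \eqref{eqn:moments}. Since $K$ is Hermitian,
\begin{equation}\label{eqn:adjoint}
\langle u^{\otimes m},\Theta_z\rangle=\langle\tilde v,\chi_z^{\otimes m}\rangle_t\qquad(z\in Z_t(F)).
\end{equation}

\begin{lem}\label{lem:diagonal}
We have $\int_{U^m}|\tilde v-v|=O(Q^{-1/2})$.
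\end{lem}
\begin{proof}
By \eqref{eqn:Fubini}, for $y\in\Omega_m(F)$,
\[
\tilde v(y)=\E_{t\in T_y}\int_{C_t^m}1_{\Omega_{2m}}(y,x)\,\Pi_t(y,x)\,u^{\otimes m}(x)\,dx .
\]
Omitting the indicator function gives $v(y)$.

For a set $J$ of the $2m$ indices, let $\epsilon_J$ be $1$ if the corresponding points impose independent conditions on $H_\delta$, and $0$ otherwise. Put $\beta_I=\sum_{J\subset I}(-1)^{|I\setminus J|}\epsilon_J$. Then
\[
1_{\Omega_{2m}}=1+\sum_{I\ne\emptyset}\beta_I .
\]
The function $\beta_I$ is bounded and depends only on the points indexed by $I$. It vanishes unless they are tied. Indeed, suppose that the condition imposed by the point with index $i\in I$ does not follow from those imposed by the other points indexed by $I$. Then $\epsilon_{J\cup\{i\}}=\epsilon_J$ for all $J\subset I\setminus\{i\}$, and the terms cancel in pairs.

Fix $I\neq\emptyset$, and let $i'\le|I|$ be the number of $x$-variables indexed by $I$. Each of the other $x$-variables integrates to $a(z)$. By Lemma~\ref{lem:tied}, the tied tuples in $C_t(F)^I$ have measure $O(Q^{-|I|/2})$; here we use $2m\le h(\delta')$. By \eqref{eqn:Fubini}, the contribution of $I$ to $\int|\tilde v-v|$ is therefore
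\[
O\Big(Q^{-|I|/2}\,\E_t\sumst_z|a(z)|^{m-i'}\Big).
\]
If $|I|\le2r$, then $m-i'\ge4r$, and this is $O(Q^{-1/2})$ by \eqref{eqn:moments}. If $|I|>2r$, it is $O(Q^{b-e-|I|/2})=O(Q^{-1/2})$ by \eqref{eqn:moduli}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inverse}]
Write $v=v^\circ+v'$, where $v^\circ$ collects the terms with $z\in Z^\circ$. Both functions are bounded, by \eqref{eqn:moments}. The same estimate and the induction hypothesis give
\[
\int_{U^m}|v'|=O\Big(\E_t\max_{z\in(Z\setminus Z^\circ)_t(F)}|a(z)|\Big)\to0 .
\]
By \eqref{eqn:Fubini} and \eqref{eqn:adjoint},
\[
\langle\tilde v,v^\circ\rangle=\E_t\sumst_{z\in Z^\circ}\ov{a(z)}^{\,m}\langle u^{\otimes m},\Theta_z\rangle .
\]
This tends to zero by Proposition~\ref{prop:Theta} and \eqref{eqn:moments}. Together with Lemma~\ref{lem:diagonal}, these estimates show that
\[
\langle v,v\rangle=\langle\tilde v,v^\circ\rangle+\langle v-\tilde v,v^\circ\rangle+\langle v,v'\rangle\to0 .
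\]
Hence $\langle v,u^{\otimes m}\rangle\to0$. Finally, $C_t^m\setminus\Omega_m$ has measure $O(Q^{-1})$ by Lemma~\ref{lem:tied}. So \eqref{eqn:Fubini} and \eqref{eqn:moments} give
\[
\langle v,u^{\otimes m}\rangle=\E_t\sumst_z|a(z)|^{2m}+O(Q^{-1}).
\]
We conclude by Lemma~\ref{lem:reduce}.
\end{proof}

\section{Construction of the cover}\label{sec:final}

Let $f$, $\delta$ and $s$ be as in Theorem~\ref{thm:main}. We shrink $T^\circ$ so that $\Sw(f|C_t)\le s$ on it. We set $G=\GL_n(\F)$ and $r=|G|s$, so that $12r\le h(\delta')$.

Let $\bar f$ be the reduction of $f$ modulo the maximal ideal of $\sO$. It takes values in the finite set $P$ of characteristic polynomials of elements of $G$. For $x\in U(F)$, let $\phi(x)\in\mathbb{C}^P$ be the standard basis vector indexed by $\bar f(x)$.

\subsection{The residual covers}
For $t\in T^\circ(F)$, let $\bar\rho_t:\pi_1(C_t)\to G$ be the reduction of $\rho_{C_t}$, and let $A$ be its image. Let $A_i$ be the lower ramification groups at a geometric point at infinity. Reduction preserves Swan conductors \cite[Chapter~1]{Ka}, so the Swan conductor at this point is
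\[
\sum_{i\ge1}\frac{|A_i|}{|A_0|}\operatorname{codim}(\F^n)^{A_i}\ \ge\ \frac1{|A_0|}\sum_{i\ge1}(|A_i|-1).
\]
The $A$-torsor has $|A|/|A_0|$ points $y$ above the given one, and each has $d_y-e_y+1=\sum_{i\ge1}(|A_i|-1)$. Hence its wildness is at most $|A|s$. Both this torsor and the induced $G$-torsor thus have wildness at most $r$, and belong to the families of Lemma~\ref{lem:covers}. In particular, all our estimates involving $\bar\rho_t$ are uniform in $t$ and $F$.

For each subgroup $A\subset G$ and each irreducible $\Ql$-representation $\tau$ of $A$, consider the locus in $Z_A$ where the sheaf defined by $\tau$ is geometrically irreducible. It is constructible. After stratifying these loci and taking their disjoint union, we obtain a family on curves $(Z,\sF)$. It has at most $r$ moduli by Lemma~\ref{lem:covers}.

\begin{lem}\label{lem:span}
For $t\in T^\circ(F)$, each coordinate of $\phi$ on $C_t(F)$ is a linear combination of at most $|G|$ functions $\chi_z$ with $z\in Z_t(F)$, with coefficients of absolute value at most one.
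\end{lem}
\begin{proof}
The coordinate is a class function on $A$, bounded by one and evaluated at Frobenius elements. Expand it in irreducible characters $\tau$. The quotient of $A$ by the geometric monodromy group $A^g$ is cyclic, and it is generated by the coset containing the Frobenius elements. If $\tau|_{A^g}$ is reducible, then Clifford theory shows that $\tau$ is induced from a proper subgroup containing $A^g$. Its character then vanishes on this coset.
\end{proof}

\subsection{The best approximation by a cover}
Let $F_j$ be the extension of $k$ of degree $j!$. From now on $F=F_j$, where $j$ tends to infinity in an infinite set which we shall repeatedly shrink. Every finite extension of $k$ lies in $F_j$ for large $j$.

A \emph{bounded sequence of covers} consists of a $k$-scheme $S$, an open subscheme $V\subset S\times U$, a torsor $\sY\to V$ under a finite group $\Gamma$, and points $\sigma_j\in S(F_j)$ such that $U_j=V_{\sigma_j}$ is non-empty. Let $\Gamma_j^g\subset\Gamma_j\subset\Gamma$ be the geometric and arithmetic monodromy groups over $U_j$. Each $x\in U_j(F_j)$ has a Frobenius conjugacy class in $\Gamma_j$. By the Chebotarev theorem, each class which occurs has density at least $1/|\Gamma|-o(1)$.

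Let $\phi^{\sY}(x)$ be the mean of $\phi$ over the points of $U_j(F_j)$ with the same class as $x$. We set $\phi^{\sY}=0$ outside $U_j$. Thus $\phi^{\sY}$ is an orthogonal projection of $\phi$.

Suppose that $t\in T^\circ(F_j)$ and that $C_t$ meets $U_j$. Let $B^g\subset B\subset G\times\Gamma_j$ be the geometric and arithmetic monodromy groups of the pair $(\bar\rho_t,\sY)$ on $C_t\cap U_j$. Let $\Sigma$ be the Frobenius coset of $B^g$, and let $N=B^g\cap(G\times1)$. This is a normal subgroup of $B$. We view $\phi$ as a class function on $B$, through the characteristic polynomial of the first component. We put
\[
\phi^N(\alpha)=|N|^{-1}\sum_{\nu\in N}\phi(\alpha\nu).
\]

\begin{lem}\label{lem:restrict}
For all $t$ outside a proportion $o(1)$, we have $\phi^{\sY}(x)=\phi^N(\Fr_x)+o(1)$, uniformly for $x\in(C_t\cap U_j)(F_j)$. Moreover, the limit points of $\int_U|\phi^{\sY}|^2$ lie in a finite set which depends only on $G$.
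\end{lem}
\begin{proof}
Apply the Bertini irreducibility theorem \cite[I.6]{Jo} to the geometric components of a fibre $\sY_\sigma$. It shows that a general $C_t$ meets $V_\sigma$ and that restriction to it preserves the geometric monodromy group. The exceptional pairs $(\sigma,t)$ form a constructible set. So $B^g\to\Gamma_j^g$ and $B\to\Gamma_j$ are surjective for $t$ outside a proportion $O(Q^{-1})$.

For such $t$, the set $\Sigma/N$ maps bijectively to the Frobenius coset of $\Gamma_j^g$. Hence $\phi^N$ is constant on the inverse image in $\Sigma$ of each conjugacy class $c$ of $\Gamma_j$. By the Chebotarev theorem, this constant is, up to $o(1)$, the mean of $\phi$ over the points of $C_t\cap U_j$ with class $c$. We now apply Lemma~\ref{lem:sample} to the indicator function of $c$ and to its product with $\phi$. This gives the first assertion.

A further application of Lemma~\ref{lem:sample} shows that, for most $t$, the integral $\int_U|\phi^{\sY}|^2$ differs by $o(1)$ from the mean of $|\phi^N|^2$ on $\Sigma$. This mean depends only on the subgroup $N\subset G$ and on the image of $\Sigma$ in $G$.
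\end{proof}

Let $U^\circ$ be the image of $\sC$ in $U$. It is open and dense, since the full incidence scheme is a vector bundle over $U$.

\begin{prop}\label{prop:Frobenian}
After passing to a subsequence, there is a bounded sequence of covers such that, for all $x\in(U^\circ\cap U_j)(F_j)$, the polynomial $\bar f(x)$ depends only on the Frobenius class of $x$ in $\Gamma_j$.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:restrict}, we can choose a subsequence and a bounded sequence of covers $\sY$ such that $\int_U|\phi^{\sY}|^2$ converges to the largest possible limit. Set $u=\phi-\phi^{\sY}$. We claim that each coordinate of $u$ is uniform.

Suppose not. Along a further subsequence, there are then a family $(S',V',\sG)$ on $U$ and points $\sigma'_j\in S'(F_j)$ such that the vector $\langle u,\theta_{\sigma_j'}\rangle$ stays away from zero. Choose a lattice in $\sG$. Let $\sY'$ be the product of $\sY$ with the torsor of bases of this lattice modulo $\ell^2$. With the points $(\sigma_j,\sigma_j')$ of $S\times S'$, this is a bounded sequence of covers. Its partition of $U(F_j)$ into Frobenius classes refines that of $\sY$, away from a set of measure $O(Q^{-1})$. Hence
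\[
\int_U|\phi^{\sY'}-\phi^{\sY}|^2=\int_U|\phi^{\sY'}|^2-\int_U|\phi^{\sY}|^2+o(1).
\]
This tends to zero by the choice of $\sY$. So $\langle\phi-\phi^{\sY'},\theta_{\sigma_j'}\rangle$ also stays away from zero.

We restrict to a curve $C_t$ and form $B$ and $N$ for $\sY'$. For most $t$, Lemma~\ref{lem:restrict} allows us to replace $\phi-\phi^{\sY'}$ by $(\phi-\phi^N)(\Fr_x)$. This is a bounded linear combination of characters of irreducible representations $\tau$ of $B$ with $\tau^N=0$.

On this curve, every geometric homomorphism $\sG\to\tau$ is zero. To see this, let $\Delta$ be the kernel of the action of the geometric fundamental group on $\sY'$. It surjects onto $N$. Its eigenvalues on $\sG$ are congruent to $1$ modulo $\ell^2$, and no root of unity other than $1$ has this property. Since $\Delta$ acts on $\tau$ through a finite group, it acts trivially on the image of $\sG\to\tau$. So this image lies in $\tau^N=0$.

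It follows that $H^2_c(\sG\otimes\tau^\vee)=0$. Deligne's bound now gives $\langle\phi-\phi^{\sY'},\theta_{\sigma_j'}\rangle_t=o(1)$ for most $t$. This contradicts Lemma~\ref{lem:sample} and proves the claim.

Theorem~\ref{thm:inverse} and Lemma~\ref{lem:span} now show that $\E_t|\langle u,\phi\rangle_t|\to0$, where the product is summed over the coordinates. By Lemma~\ref{lem:sample}, we get $\int_U|u|^2=\langle u,\phi\rangle\to0$. The values of $\phi$ are standard basis vectors. Hence there is a function $\Psi_j$ from the conjugacy classes of $\Gamma_j$ to $P$ such that
\begin{equation}\label{eqn:Frob}
\bar f(x)=\Psi_j(\Fr_x)
\end{equation}
for all $x\in U_j(F_j)$ outside an exceptional set of size $o(Q^d)$.

It remains to show that no $x\in(U^\circ\cap U_j)(F_j)$ is exceptional when $j$ is large. For such $x$, all but a proportion $O(Q^{-1})$ of $T_x$ lies in $T^\circ$. Any point $y\neq x$ lies on $C_t$ for a proportion $Q^{1-d}$ of the $t\in T_x$. So some $C_t$ with $t\in T^\circ(F_j)$ passes through $x$ and contains only $o(Q)$ exceptional points, uniformly in $x$. On $C_t\cap U_j$, the validity of \eqref{eqn:Frob} depends only on the Frobenius class in $B$. By the Chebotarev theorem, if it failed once, it would fail for at least $Q/(2|G||\Gamma|)$ points. So it holds at $x$.
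\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the covers given by Proposition~\ref{prop:Frobenian}, and replace $V$ by $V\cap(S\times U^\circ)$. Among the closed subsets of $S_{\ov k}$ which contain $\sigma_j$ for infinitely many $j$, choose a minimal one. It is irreducible. Let $S_0$ be a dense open subscheme of it, with the reduced structure, over which the fibres of $V$ are non-empty. After passing to a subsequence, all $\sigma_j$ lie in $S_0$, and every dense open subset of $S_0$ contains $\sigma_j$ for large $j$.

Fix one index $j_0$, and set $\sigma=\sigma_{j_0}$ and $Y=\sY_\sigma$. The morphism $Y\to U$ is \'etale and dominant. We show that it satisfies the condition of Theorem~\ref{thm:Drinfeld}.

Let $C\to Y$ be a smooth curve. Tameness is a geometric property, so we can assume that $C$ is geometrically connected over a finite extension of $F_{j_0}$. Let $W\subset S_0\times C_{\ov k}$ be the inverse image of $V$. It contains $\{\sigma\}\times C_{\ov k}$. After shrinking $S_0$ around $\sigma$, we can assume that all its fibres are non-empty. The pair $(\bar\rho_C,\sY)$ defines a $G\times\Gamma$-torsor on $W$. For a geometric point $\xi$ of $S_0$, let $B_\xi$ be its monodromy group on $W_\xi$, and let $N_\xi=B_\xi\cap(G\times1)$.

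We first show that $N_{\sigma_j}$ is an $\ell$-group for large $j$. For such $j$, the arithmetic image of $\bar\rho_C$ over $F_j$ equals its geometric image. So the Frobenius coset of $B_{\sigma_j}$ contains an element $(1,\gamma)$. It then contains $(\nu,\gamma)$ for every $\nu\in N_{\sigma_j}$. By the Chebotarev theorem, both elements are Frobenius elements of $F_j$-points of $W_{\sigma_j}$. The images of these points in $U_j$ have the same class in $\Gamma_j$. By Proposition~\ref{prop:Frobenian}, $\nu$ has the characteristic polynomial of the identity. Thus $N_{\sigma_j}$ consists of unipotent elements, and it is an $\ell$-group.

Let $\eta$ be the geometric generic point of $S_0$. Choose a finite surjective morphism $S_1\to S_0$, with $S_1$ normal and integral, such that the geometric components of the torsor on $W_\eta$ are defined over the function field of $S_1$. The scheme $W\times_{S_0}S_1$ is normal. So one of these components extends to a reduction of the structure group to $B_\eta$ on the whole of it. It follows that every $B_\xi$ is conjugate to a subgroup of $B_\eta$. Equality holds on a dense open subset, since geometric connectedness of fibres is a constructible condition.

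Taking $\xi=\sigma_j$ with $j$ large, we see that $N_\eta$ is an $\ell$-group. Taking $\xi=\sigma$, we see that $N_\sigma$ is one too. Since $C$ maps to $Y$, the $\Gamma$-torsor is trivial on $W_\sigma=C_{\ov k}$. Therefore $N_\sigma$ is the whole geometric image of $\bar\rho_C$. The kernel of $\GL_n(\sO)\to G$ is pro-$\ell$, so the geometric image of $\rho_C$ is pro-$\ell$. In particular, $\rho_C$ is tame. Theorem~\ref{thm:Drinfeld} now shows that $f$ is lisse.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gap}]
Suppose that $f$ is not lisse, and let $s$ be the largest integer satisfying \eqref{eqn:threshold}. There is $c>0$ such that $s\ge c\,\delta^d\geq 1$ for all large $\delta$. By Theorem~\ref{thm:main}, every dense open subset of $T_\delta$ contains a closed point $t$ with $\Sw(f|C_t)>s$.

Suppose that $f$ is lisse. We shrink $U$ to the complement of a hypersurface section of $X$; this does not change $\Sw(f|C_t)$ for general $t$. By \cite[\S3]{EK}, the ramification of a lisse sheaf on $U$ is bounded by an effective Cartier divisor $D$ on the normalization of $X$. If $H$ is the hyperplane class, we get for general $t$
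\begin{equation}\label{eqn:linear}
\Sw(f|C_t)\le(D\cdot H^{d-1})\,\delta^{d-1}.
\end{equation}
This proves (1).
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Deligne}]
Let $U_1$ be the given variety. We can assume that it has dimension at least two and, after replacing $k$ by its field of constants, that it is geometrically connected. By Chow's lemma, its compactification has a normal projective modification $X$ which is an isomorphism over a dense open $U\subset U_1$. Then \eqref{eqn:linear} holds with the pull-back of $D$. So the hypothesis of Theorem~\ref{thm:main} is satisfied for large $\delta$, and $f|_U$ is lisse.

Let $Y\to U$ be a finite \'etale cover which trivializes the resulting representation modulo the maximal ideal of $\sO$. Then $\rho_C$ is tame for all smooth curves $C\to Y$. We conclude by applying Theorem~\ref{thm:Drinfeld} to $Y\to U_1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sing}]
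The singular locus has dimension at most $d-2$, so a general complete intersection curve avoids it. Hence the general $C_t$ is proper, and $\Sw(f|C_t)=0$. We apply Theorem~\ref{thm:main} with $s=1$ and $\delta$ large.
\end{proof}

\end{document}
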